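\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\lambda}

\title{Classical Branch-and-Bound Solves the Random Asymmetric TSP in Polytime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical branch-and-bound algorithm for the asymmetric travelling salesman problem bounds each node by the assignment relaxation and branches on a shortest subtour. It has long been observed to solve large random instances. Bellmore and Malone claimed in 1971 that its average running time is polynomial, but their argument was found to be flawed.

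We prove that this algorithm, unmodified, explores polynomially many nodes with high probability when the costs are independent uniform or exponential variables. This answers a question of Bell and Frieze. The branching rule is essential: if the algorithm branches on a longest subtour instead, its tree has $\exp(n^{1/3+o(1)})$ nodes.
\end{abstract}

\section{Introduction}

Branch-and-bound routinely solves instances far larger than its worst case would allow, and few theorems account for this. Dey, Dubey and Molinaro~\cite{DDM} gave one: the standard algorithm builds a tree of polynomial size on random binary programs with a fixed number of constraints. Their result has been extended to other distributions~\cite{BDHT,BDM}. It does not reach the combinatorial problems on which the method made its name, because there the number of constraints grows with the instance. We settle a long-standing question of this kind.

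Given an $n\times n$ cost matrix $(c_{ij})$, the asymmetric travelling salesman problem is
\begin{equation}
\OPT=\min\Big\{\sum_{i=1}^n c_{i\sigma(i)} : \sigma \text{ is a permutation with a single cycle}\Big\}. \tag{ATSP}
\end{equation}
Allowing all permutations gives the \emph{assignment relaxation}. The cycles of a permutation are called its \emph{subtours}. In a \textbf{random instance} the $n^2$ costs are independent, and are either all uniform on $[0,1]$ or all exponential with mean $1$. An event holds \emph{with high probability} (whp) if its probability tends to $1$ as $n\to\infty$.

\begin{thm}\label{thm:main}
Consider branch-and-bound with the following rules:
\begin{itemize}
\item Bounding rule: the assignment relaxation.
\item Partitioning rule: take a shortest subtour $e_1,\dots,e_\ell$ of the node's optimal assignment. The $j$th child forbids $e_j$ and forces $e_1,\dots,e_{j-1}$.
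\item Node selection rule: take an open node of smallest bound.
\end{itemize}
There is an absolute constant $C$ such that whp this algorithm solves a random instance of ATSP with a tree of at most $n^C$ nodes.
\end{thm}

This is the textbook algorithm~\cite{Murty,BM,BT}, and the successful codes of~\cite{CT,MP} are built on it. In~\cite{DDM} every choice of branching variable gives a polynomial tree. Here the choice of subtour is decisive.

\begin{thm}\label{thm:long}
If ``shortest'' is replaced by ``longest'' in Theorem~\ref{thm:main}, then whp the tree has $\exp(n^{1/3+o(1)})$ nodes.
\end{thm}

Bellmore and Malone~\cite{BM} argued that subtour elimination takes polynomial expected time, because each assignment it examines should be a tour with probability of order $1/n$. Lenstra and Rinnooy Kan~\cite{LRK} and Zhang~\cite{Zhang} showed that the argument fails. Karp~\cite{Karp} proved that the gap between the two problems tends to zero. Frieze and Sorkin~\cite{FS} reduced it to $O(\log^2 n/n)$ and obtained an exact algorithm with running time $\exp(n^{1/2+o(1)})$. Bell and Frieze~\cite{BF} give an enumeration algorithm with running time $\exp(\log^{2+o(1)}n)$, and ask whether some branch-and-bound algorithm is polynomial whp. Theorem~\ref{thm:main} shows that the classical one is. Both~\cite{DDM} and~\cite{BDM} report an earlier preprint of Frieze as giving a superpolynomial lower bound for all trees based on the assignment relaxation. By Theorem~\ref{thm:main}, no such bound can hold with probability bounded away from zero.

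As in~\cite{DDM}, we bound a gap and count the solutions inside it. This cannot be done at the root, where $\exp(n^{1/3+o(1)})$ assignments are cheaper than the best tour. We show that the algorithm disposes of all subtours somewhat shorter than $\sqrt n$ by branching on only $n^{o(1)}$ nodes. The remaining gap is then $O((\log n/n)^{3/2})$, and a window of that width contains polynomially many assignments.

Section~\ref{sec:pre} fixes notation. Section~\ref{sec:near} studies near-optimal assignments, and Section~\ref{sec:cost} bounds the cost of removing subtours. Section~\ref{sec:tree} analyzes the upper part of the tree. Sections~\ref{sec:main} and~\ref{sec:long} prove the two theorems, and Section~\ref{sec:final} lists what remains open.

\section{Preliminaries}\label{sec:pre}

\subsection{Branch-and-bound}

The \emph{cell} of a node is the set of assignments that respect its forced and forbidden arcs. Its \emph{solution} is the cheapest member of the cell, and its \emph{bound} is the cost of that member. Ties between subtours go to the one containing the smallest city, and the arcs of a subtour are listed starting from its smallest city. Children with empty cells are dropped. The algorithm stops when it selects a node whose solution is a tour.

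The children of a node partition those members of its cell that do not contain the chosen subtour. Hence distinct nodes have distinct solutions. We work with the full tree, obtained by branching on every node whose solution is not a tour. The algorithm branches on all its nodes of bound less than $\OPT$ and on none of bound greater than $\OPT$. Each node has at most $n$ children, so it suffices to count the nodes of bound at most $\OPT$.

Loops count as subtours of length one. Theorem~\ref{thm:main} also holds if they are forbidden from the start, since this only contracts the branchings on loops, each of which has a single child.

\subsection{Notation}

We write $\la=\ln n$, $\eta=n^{-3/2}$ and $\Delta=\la^{3/2}\eta$. The letters $c,C$ denote positive absolute constants that may change from line to line. We assume $n$ is large and ignore rounding.

A \emph{matching} is a bijection from the rows to the columns of a weight matrix $W=(w_{ij})$, viewed as a set of edges. Its cost is $w(M)$, and its \emph{sign} is its sign as a permutation. Distinct matchings almost surely have distinct costs. The cheapest matching is $M_0$, and $d(M,M')$ is the number of rows on which $M$ and $M'$ differ. An edge is \emph{light} if its weight is less than $8/n$, and \emph{cheap} if its weight is at most $\la^4/n$.

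For a family $\cA$ of matchings, the \emph{excess} of a member is its cost minus the least cost in $\cA$, and $\cA[x]$ is the set of members of excess at most $x$. An edge is \emph{$x$-variable} in $\cA$ if it lies in some but not all members of $\cA[x]$. The set of rows of these edges is $U(\cA,x)$. A family is \emph{fixed} if it does not depend on $W$.

A \emph{restriction} $F$ is a satisfiable list of constraints on distinct edges, each forcing or forbidding its edge. The matchings obeying it form the family $\cM_F$, whose optimum is $M_F$. Consider the matchings that obey the first $j-1$ constraints. The \emph{margin} $\xi_j$ is the least cost of one containing the $j$th edge minus the least cost of one omitting it.

\subsection{Random instances}

Until the end of Section~\ref{sec:main} the costs are exponential. We use the symmetry exploited by Karp~\cite{Karp}. Let $W$ have independent exponential entries, and let $\pi$ be an independent uniform bijection from columns to rows. The rows are the cities, and $w_{ij}$ is the cost of going from $i$ to $\pi(j)$. The numbering of the cities used for breaking ties is a further independent permutation. This generates a random instance.

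We call $(j,\pi(j))$ a \emph{link}. The subtours of a matching $M$ are the cycles of $\pi\circ M$, viewed as sets of edges. The \emph{girth} of $M$ is the length of its shortest subtour.

Let $P_1,P_2,\dots$ be the subtours of $M_0$ in the algorithm's order, with lengths $p_1\le p_2\le\cdots$. The permutation $\pi\circ M_0$ is uniform and independent of $W$. So given $W$ and the lengths, the row sets of the $P_a$ are uniformly random disjoint sets. Let $\cS_a$ be the family of matchings containing none of $P_1,\dots,P_a$, and let $g_a$ be its least cost. We write $\cS(\ell)$ and $g(\ell)$ when $a$ is the number of subtours of $M_0$ of length at most $\ell$.

The numbers of cycles of lengths $\ell\le\sqrt n$ in a uniform permutation are within total variation $o(1)$ of independent Poisson variables with means $1/\ell$~\cite{AT}. So whp $p_1\le\la$, at most $0.6\la$ of the $p_a$ are below $\sqrt n$, and at most $\ln\la$ of these lie in any interval $[2^j,2^{j+1})$. We assume this throughout. We also use the identity $\E\,2^{\#\text{cycles}}=n+1$.

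\begin{lemma}\label{lem:links}
Let $h\le\sqrt n$. Condition on $W$, on the numbering, on the list of all subtours of $M_0$ of length at most $h$ with their links, and on the presence of some further links. Let $V$ be the set of rows entered by known links, and suppose $|V|\le n^{0.6}$. Fix a matching $M$, a set of $m\ge1$ rows outside $V$, and $\ell\le\sqrt n$. The probability that these rows lie on one subtour of $M$ with exactly $\ell$ rows outside $V$ is at most $(2/n)(2\ell/n)^{m-1}$.
\end{lemma}

\begin{proof}
Suppose the link $(j,i)$ is present but not known. Exchange $\pi(j)$ and $\pi(j')$, where the link of $j'$ is not known and $j'$ is not within $h$ steps of $j$ on a subtour of $M_0$. This preserves the conditioning. There are at least $n/2$ choices of $j'$, and $j'$ can be recovered as the column now linked to $i$. So each unknown link has conditional probability at most $2/n$, even after $\sqrt n$ more links are exposed.

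Follow the subtour from the first given row, exposing links one at a time. There are at most $\ell^{m-1}$ choices for the times at which the other given rows are reached. Each choice prescribes the outcome of $m$ exposures.
\end{proof}

The next lemma is the isolation argument of~\cite{MVV,BV}.

\begin{lemma}\label{lem:margin}
(a) Fix a restriction $F$ and nonnegative functions $f_j$ that vanish at $\pm\infty$. If $X\ge0$ does not depend on the weights of the edges named in $F$, then $\E[X\prod_jf_j(\xi_j)]\le\E X\prod_j\int f_j$.

(b) Given the row sets of $P_1,P_2,\dots$, the expected number of edges of $P_{a'}$ that are $x$-variable in $\cS_a$ is at most $2xnp_{a'}$, for all $a\ge0$ and $a'\ge1$.
\end{lemma}

\begin{proof}
(a) The margin $\xi_j$ is the weight of the $j$th edge plus a quantity that does not involve the first $j$ edges. Integrate out the edges in order, using that their densities are at most $1$.

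(b) Fix one of the $np_{a'}$ edges $e$ in the rows of $P_{a'}$, and fix all other weights. On the event $e\in M_0$, neither $M_0$ nor $\cS_a$ depends on $w_e$. Then $e$ is $x$-variable only if $w_e$ lies in an interval of length $2x$.
\end{proof}

\section{Matchings near the optimum}\label{sec:near}

This section concerns $W$ alone. Call a restriction $F$ \emph{$t$-regular} if the following hold.
\begin{enumerate}
\item[(R1)] For every $s\ge0$, the set $\cM_F[s\eta]$ has at most $\exp(C(t+s^{2/3}))$ members, all within distance $C\sqrt n(t^{1/2}+s^{1/3})$ of $M_F$.
\item[(R2)] Appending one constraint changes the optimum on at most $C\sqrt{nt}$ rows. Forbidding one more edge raises its cost by at most $Ct/n$.
\item[(R3)] The set $\cM_F[Ct^{3/2}\eta]$ contains matchings of both signs.
\item[(R4)] For every $x\ge Ct^{3/2}\eta$ we have $|U(\cM_F,x)|\le Cn^2x$.
\end{enumerate}
Regularity does not depend on the weights of the edges named in $F$. The cube root in (R1) agrees with the scaling exponent predicted by Aldous and Percus~\cite{AP}.

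\begin{thm}\label{thm:reg}
Let $\la\le t\le\la^{12}$. A fixed restriction with at most $\la^{10}$ constraints is $t$-regular with probability at least $1-n^Ce^{-t}$. With the same probability,
\begin{enumerate}
\item[\rm(R5)] $M_0$ has at least $0.6n$ light edges, and there are numbers $u_i,v_j$ with total $w(M_0)$ and $u_i+v_j\le\min\{w_{ij},Ct/n\}$ for all $i,j$.
\end{enumerate}
\end{thm}

We prove this in Section~\ref{sec:regproof}. We first give two lemmas in the opposite direction, which say that the optimum of any fixed family has close competitors. Both are proved by raising the weights of the optimum in a way that expands volume.

\begin{lemma}\label{lem:growth}
Let $\cA$ be a fixed family with optimum $\sigma$, and let $0<x\le1/n$ and $0<\delta\le nx/32$. The following hold simultaneously with probability at most $e^{-\delta n/6}$:
\begin{enumerate}
\item[\rm(i)] $\sigma$ has at least $n/2$ light edges;
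\item[\rm(ii)] $16\delta\,d(M,\sigma)/n\le\max\{x,\,w(M)-w(\sigma)\}$ for all $M\in\cA$;
\item[\rm(iii)] $|U(\cA,x)|\le n^2x/1000$.
\end{enumerate}
\end{lemma}

\begin{proof}
Process the edges of $\sigma$ in row order. Let $w$ be the weight of the current edge, and let $\theta\le\infty$ be the weight at which $\sigma$ would stop being optimal, given the other current weights. Replace $w$ by
\[
w+\delta\min\{w,\ 8/n,\ 16(\theta-w)/(nx)\}.
\]
This is an increasing bijection of $[0,\theta)$ with slope at least $1-16\delta/(nx)\ge1/2$. So the composite map is a bijection of the set of matrices with optimum $\sigma$, and its Jacobian is the product of the slopes.

Suppose (i)--(iii) hold, and put $U=U(\cA,x)$. A member $M$ loses at most $8\delta\,d(M,\sigma)/n$ of its excess during the process. By (ii), an excess above $x$ therefore stays above $x/2$. So in a row outside $U$ the third term of the minimum exceeds $8/n$. The slope there is $1+\delta$ for a light edge and $1$ otherwise. The Jacobian is thus at least
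\[
(1+\delta)^{n/2-|U|}\big(1-16\delta/(nx)\big)^{|U|}\ge e^{\delta n/5}.
\]
The density of $W$ falls by a factor of at most $e^{8\delta}$, and the image has probability at most $1$.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $\cA$ be a fixed family and $0<\delta\le1/2$. Let $B$ be a set of matrices in each of which the optimum of $\cA$ has at least $n/2$ light edges. If $\Pr(W\in B)>Ne^{-\delta n/3}$, then $B$ contains more than $N$ matrices $W_1,W_2,\dots$ whose optima $\sigma_1,\sigma_2,\dots$ are distinct and satisfy
\begin{equation}\label{eq:mutual}
w_s(\sigma_t)-w_s(\sigma_s)\le16\delta\,d(\sigma_s,\sigma_t)/n\qquad\text{for all }s,t,
\end{equation}
where $w_s$ denotes cost in $W_s$.
\end{lemma}

\begin{proof}
Replace each weight $w$ on the optimum by $w+\delta\min\{w,8/n\}$. On the part of $B$ with a given optimum, this map is injective and multiplies probability by at least $(1+\delta)^{n/2}e^{-8\delta}\ge e^{\delta n/3}$. So some matrix has more than $N$ preimages in $B$, and their optima are distinct. Two preimages differ by at most $8\delta/n$ in every entry. Since $w_t(\sigma_t)\le w_t(\sigma_s)$, we obtain \eqref{eq:mutual}.
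\end{proof}

\begin{cor}\label{cor:E}
Whp $W$ has the following properties, whose conjunction we call $\cE$.
\begin{enumerate}
\item[\rm(a)] For $\la\le m\le\la^{10}$, every restriction with at most $m$ constraints is $3m\la$-regular. Also {\rm(R5)} holds with $t=\la^2$.
\item[\rm(b)] If $F$ has at most $\la$ constraints and $\la^{3.01}\eta\le x\le1/n$, then $|U(\cM_F,x)|\ge cn^2x$.
\item[\rm(c)] Every row and column meets at most $2\la^4$ cheap edges.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is a union bound over at most $e^{2.1m\la}$ restrictions, and (c) is a Chernoff bound. For (b), write $x=s\eta$ and apply Lemma~\ref{lem:growth} to $\cM_F$ with $\delta=cs^{2/3}/n$. Under (a), condition (i) follows from (R2) and (R5), and (ii) follows from (R1). The failure probability $\exp(-cs^{2/3})\le\exp(-\la^{2.006})$ allows a union bound over $F$ and dyadic $s$.
\end{proof}

Let $\cU$ be the union of the sets $\cM_F[\la^4\eta]$ over all $F$ with at most $\la$ constraints. It depends only on $W$. On $\cE$ it has at most $\exp(\la^3)$ members, all within distance $C\sqrt n\la^2$ of $M_0$. By (R5), on $\cE$ every matching of cost at most $w(M_0)+C\la^3/n$ uses only cheap edges.

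\subsection{Proof of Theorem~\ref{thm:reg}}\label{sec:regproof}

We first treat the empty restriction. We compare the optimal dual solution with a model that has more independence. The law of the gaps between the potentials goes back to Nair, Prabhakar and Sharma~\cite{NPS}. Closely related changes of variables appear in~\cite{BF} and in the work of Mordant~\cite{Mordant}.

\paragraph{The dual solution.}
Fix a row, and let $\rho$ be its column in $M_0$. Name every row after its column in $M_0$. An edge $(i,j)$ with $i\ne j$ becomes an arc of length $w_{ij}-w_{ii}$, and a matching becomes a set of disjoint directed cycles. There is no negative cycle. Let $-v_j$ be the distance from $j$ to $\rho$, let $\phi(j)$ be the next vertex on the shortest path, and put $u_j=w_{jj}-v_j$.

The reduced costs $w_{ij}-u_i-v_j$ are nonnegative, and they vanish on $M_0$ and on the tree arcs $(j,\phi(j))$. These conditions almost surely identify $M_0,\phi,u,v$, where $(u,v)$ is taken up to a shift $(u+z,v-z)$. The change of variables from the $2n-1$ tight weights to $(u,v)$ is unimodular. Put $\Lambda(u)=\sum_j(u+v_j)^+$. Then $(\rho,\phi,u,v)$ has density
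\[
(n-1)!\prod_je^{-\Lambda(u_j)}
\]
on the set where $\phi$ is a tree directed to $\rho$ and $u_i+v_j\ge0$ on tight edges. Given these data, the other weights are $(u_i+v_j)^++\zeta_{ij}$ with independent exponentials $\zeta_{ij}$.

\paragraph{The reference model.}
Put $\Lambda_j=\Lambda(-v_j)$ and $N(u)=|\{j:u+v_j\ge0\}|=\Lambda'(u)$. Choose $\rho$ uniformly, and choose $v$ with density
\[
\frac{(n-1)!}{n}\prod_je^{-\Lambda_j}=\frac{(n-1)!}{n}\exp\Big(-\sum_{i<j}|v_i-v_j|\Big).
\]
This is a probability density: after sorting so that $v_1>\dots>v_n$, the gaps $v_j-v_{j+1}$ are independent exponentials of rates $j(n-j)$. We use this numbering from now on. Independently for each $j$, choose $u_j\ge-v_j$ with density $N(u)e^{\Lambda_j-\Lambda(u)}$, and then choose $\phi(j)$ uniformly from $\{1,\dots,N(u_j)\}$. The value $\phi(\rho)$ is a dummy. Take independent exponentials $\zeta_{ij}$ for all pairs.

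Multiplying out shows that the true density is at most $n^2$ times the reference density. So it suffices to bound failure probabilities in the reference model.

\paragraph{Basic estimates.}
We have $\Lambda_j=\sum_{i<j}E_i/(n-i)$ with independent standard exponentials $E_i$. Except with probability $e^{-n^c}$, therefore, $\Lambda_j\le C(j+n^{0.1})/n$ for all $j\le0.6n$. Fix such a $v$. Since $\Lambda(u_i)-\Lambda_i$ is a standard exponential,
\[
\Pr(N(u_i)\le j)\le C(j+n^{0.1})/n\qquad\text{and}\qquad\Pr(N(u_i)\ge n/2)\ge c.
\]
Summing over dyadic ranges of $N(u_i)$ gives
\begin{equation}\label{eq:step}
\frac cn\,\mathbf 1(j\le n/2)\le\Pr(\phi(i)=j)\le q_j:=\frac Cn\Big(\ln\frac{2n}j+\frac{n^{0.1}}j\Big).
\end{equation}
Note that $\sum_jq_j^2\le C/n$ and $\max_jq_j\le Cn^{-0.9}$.

Generate $m\le n$ vertices in turn, each either uniform or the image of its predecessor under $\phi$. Then
\begin{equation}\label{eq:birthday}
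\Pr(\text{all are distinct})\le Ce^{-2c_0m^2/n}
\end{equation}
for a constant $c_0>0$. Indeed, by \eqref{eq:step}, except with probability $e^{-cm}$ the first half contains a repetition or at least $cm$ vertices $j\le n/2$. In the latter case each later vertex repeats one of these with probability at least $cm/n$.

\paragraph{Properties (R5) and (R2).}
The law of the gaps gives $\E e^{n(v_1-v_n)/4}\le n^C$. Each $(u_j+v_n)^+$ is dominated by an exponential of rate $n$. So $v_1-v_n$ and all sums $u_i+v_j$ are at most $Ct/n$ with the required probability. The weight $u_j+v_j$ is dominated by an exponential of rate $j$. For $j\ge n/4$ it is therefore light with probability at least $1-e^{-2}$, independently given $v$. A Chernoff bound completes (R5).

By \eqref{eq:birthday}, the tree has height at most $C\sqrt{nt}$. The cheapest matching that uses an arc $(\rho,z)$ closes it along the tree path from $z$ to $\rho$. Its excess is the reduced cost of that arc, which is at most $v_1-v_n+\zeta_{\rho z}$. This is at most $Ct/n$ for the best $z$. So (R2) holds for constraints in the chosen row, and we take a union bound over rows.

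\paragraph{Property (R1).}
Consider a matching $M$ at distance $m\ge1$ from $M_0$ that uses $j$ non-tree arcs. Deleting those arcs leaves $j$ disjoint tree paths with $m$ vertices in all. There are $n^j$ ordered choices of starting vertices, at most $m^j/j!$ choices of lengths, and $j!$ ways to join ends to starts. Each matching is counted $j!$ times. The reduced cost of a joining arc is at least its $\zeta$, and $\E e^{-\beta\zeta}\le1/\beta$. By \eqref{eq:birthday}, the sum
\[
\sum_{M\ne M_0}\exp\big(c_0\,d(M,M_0)^2/n-\beta(w(M)-w(M_0))\big)
\]
is bounded by a variable whose reference expectation is at most
\[
C\sum_{m\le n}e^{-c_0m^2/n}\sum_j\frac{(nm/\beta)^j}{j!}\le Cn\exp(Cn^3/\beta^2).
\]
Take $\beta=n^{3/2}/\sqrt\tau$. By Markov's inequality, with the required probability the sum is at most $e^{C\tau}$ for all integers $\tau\ge t$. Choosing $\tau=\lceil t+s^{2/3}\rceil$ gives both parts of (R1).

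\paragraph{Property (R3).}
Let $h=c_1\sqrt{n/t}$ with $c_1$ small. Call a vertex $z\le n/2$ \emph{rich} if $z,\phi(z),\dots,\phi^h(z)$ are distinct and differ from $\rho$, and at least $ch$ of the vertices $y=\phi^i(z)$ with odd $i<h$ have $N(u_y)\ge n/2$.

Sample $t$ vertices $z\le n/2$ independently and expose their paths in turn, stopping a path when it reaches $\rho$ or a vertex already seen. Each vertex reached contributes a value $q_j$ of conditional mean at most $C/n$. By a Chernoff bound, these values sum to at most $Cth/n$, except with probability $e^{-n^c}$. While this bound holds, a sample fails to be rich with conditional probability at most $Cth^2/n+o(1)\le1/10$. So the $t$th moment of the fraction of vertices that are not rich is at most $10^{-t}+e^{-n^c}$. With the required probability, at least half of the vertices $z\le n/2$ are rich.

There are then $cnh$ pairs $(y,z)$ as above. Each is an arc of reduced cost $\zeta_{yz}$ that closes a tree path into a cycle of even length, and such a cycle changes the sign. Except with probability $e^{-t}$, the smallest of these reduced costs is at most $t/(cnh)\le Ct^{3/2}\eta$.

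\paragraph{Property (R4).}
Here we use the true model. Suppose that (R2) holds and that $U=U(\cM_\emptyset,x)$ has at least $8n^2x$ rows. Choose $t$ rows of $U$ in turn, each outside the rows changed by the cheapest ways of changing the earlier ones. Since $x\ge Ct^{3/2}\eta$, there are at least $(4n^2x)^t$ choices. Force their edges of $M_0$ in reverse order. Every margin of the resulting restriction lies in $[-x,0]$. By Lemma~\ref{lem:margin}(a), the expected number of such restrictions is at most $(n^2x)^t$. So the event has probability at most $4^{-t}$. Take a union bound over dyadic $x\le1/n$.

\paragraph{General restrictions.}
Forcing an edge removes its row and column. Instead of forbidding an edge, add $n^{-1/2}$ to its weight. Altogether this multiplies the density by at most $2$, so the bounds above apply to the modified matrix. Since $u_i+v_j\le Ct/n$, each modified edge has reduced cost at least $n^{-1/2}/2$. So the optimum and the matchings constructed for (R2) and (R3) avoid the modified edges. Properties (R1) and (R4) pass to subfamilies with the same optimum. \qed

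\section{The cost of removing subtours}\label{sec:cost}

We show that a matching of girth $\ell$ can be only about $1/(n\ell)$ cheaper than one whose subtours are all long. We use the following scales, whose decimal exponents are chosen only to leave room between them:
\begin{gather*}
h_0=\sqrt n\,e^{-\la^{0.1}},\qquad h_1=\sqrt n\,\la^{-3},\qquad h_2=\sqrt n\,\la^{-1.45},\\
r_0=\sqrt n\,\la^{3.01},\qquad r_1=\sqrt n\,e^{-\la^{0.2}},\qquad b(\ell)=\frac{\la^{0.06}}{n\max\{\ell,h_0\}}.
\end{gather*}
Let $k$ be the number of subtours of $M_0$ of length at most $h_0$, and put $T_0=g_k+b(h_0)$.

Order the rows at random, independently of everything else, and let $R_r$ consist of the first $r$. We call its members \emph{terminals}. Let $\cF_r$ be the family of matchings all of whose subtours meet $R_r$, and let $\cF_r^\pm$ be its two sign classes. These families do not depend on $W$. Let $g^*$ be the least cost in $\cF_{r_1}$.

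A family $\cA$ with optimum $\sigma$ is \emph{tame} if $\cE$ holds, if $\cA[\la^{3.05}\eta]\subseteq\cM_F[\la^{3.3}\eta]$ for some $F$ with at most $\la$ constraints, and if
\begin{equation}\label{eq:tame}
d(M,\sigma)\le C\sqrt n\,\la^{1.1}+Cn^2\la^{-1.1}\big(w(M)-w(\sigma)\big)\qquad\text{for all }M\in\cA.
\end{equation}
In that case $\cA[\la^{3.05}\eta]\subseteq\cU$, and $\sigma$ has at least $n/2$ light edges.

\begin{thm}\label{thm:cost}
Whp the following hold.
\begin{enumerate}
\item[\rm(a)] $g^*\le g(h_1)+\la^{3.04}\eta$. For $h_0\le\ell\le h_2$, every matching of girth at least $\ell$ costs at least $g^*-\la^{0.04}/(n\ell)$.
\item[\rm(b)] If $M$ has sign $\epsilon$, girth above $h_2$ and cost at most $g^*+\la^2\eta$, then $\cF^\epsilon_{r_1}$ is tame and its optimum costs at most $w(M)+\Delta$.
\end{enumerate}
\end{thm}

\subsection{The subtours of the root}

\begin{lemma}\label{lem:root}
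Whp the following hold.
\begin{enumerate}
\item[\rm(a)] $g(h_1)-g_0\le C\la^3/n$, and $g(h_1)-g(\ell)\le\la^{0.02}/(n\ell)$ for $\la\le\ell\le h_1$.
\item[\rm(b)] $\prod_{a\le k}\big(1+np_a(T_0-g_{a-1})\big)\le n^C$.
\item[\rm(c)] No cheap edge outside $M_0$ has both ends on subtours of $M_0$ of length at most $h_1$. The optimum of $\cS(h_1)$ has girth above $h_1$.
\item[\rm(d)] Every subfamily of $\cS':=\cS(h_1\la^{-0.02})$ whose optimum costs at most $g(h_1)+\la^{3.06}\eta$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\cE$. A member of $\cS_a$ obeys a restriction $F$ that forbids one edge from each of $P_1,\dots,P_a$, and then $\cM_F\subseteq\cS_a$. In particular, the optimum of $\cS_a$ has the form $M_F$.

(a) Write the optimum of $\cS_{a-1}$ as $M_F$. By (R2), $g_a-g_{a-1}\le C\la^2/n$. Moreover $g_a-g_{a-1}\le x$ whenever $P_a$ has a row in $U(\cM_F,x)$. Put
\[
y_a=np_a\big(\min\{g_a-g_{a-1},1/n\}-\la^{3.01}\eta\big)^+ .
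\]
By Corollary~\ref{cor:E}(b), $\Pr(y_a>y)\le e^{-cy}$ given $W$, the lengths and the earlier subtours. So whp $y_a\le\la^{0.01}$ whenever $p_a\le h_1$. For $\la\le p_a\le h_1$ the truncation at $1/n$ is then inactive, and $g_a-g_{a-1}\le2\la^{0.01}/(np_a)$. Sum over the dyadic ranges of $p_a$.

(b) There are $O(\ln^2\la)$ factors with $p_a<\la$ or $p_a>h_0/\la$, and each is at most $\la^C$. Every other factor is at most $2+\sum_{a\le a'\le k}y_{a'}p_a/p_{a'}$. Let $N_j$ count the indices $a\le k$ with $p_a\in[2^j,2^{j+1})$, and let $Y_j$ be the sum of their $y_a$. Then
\[
\sum_{a\le a'\le k}y_{a'}\frac{p_a}{p_{a'}}\le\sum_{i\le j}2^{i-j+1}N_iY_j\le2\sum_j(N_j^2+Y_j^2).
\]
Dominate the $y_a$ by independent exponentials and use the Poisson approximation. The last sum then has $O(\la)$ independent terms with bounded second moments, so it is $O(\la)$ whp.

(c) The subtours in question cover a random set $V$ of $O(h_1\ln\la)$ rows. The expected number of offending edges is $O(n\la^4|V|^2/n^2)=o(1)$. The optimum of $\cS(h_1)$ uses only cheap edges, so it has no subtour inside $V$. Any other subtour of length at most $h_1$ contains a row outside $V$ where this optimum differs from $M_0$. There are at most $C\sqrt n\la^2$ such rows. By Lemma~\ref{lem:links}, such a subtour exists with probability $O(\sqrt n\la^2h_1/n)=o(1)$.

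(d) By Lemma~\ref{lem:margin}(b), whp no edge of any $P_a$ with $p_a\le h_1\la^{-0.2}$ is $\la^{3.1}\eta$-variable in $\cS'$. From each such $P_a$ choose an edge omitted by the optimum of $\cS'$, and let $F$ forbid these edges. By (a), $w(M_F)\ge g(h_1)-\la^{3.22}\eta$. Hence $\cS'[\la^{3.1}\eta]\subseteq\cM_F[\la^{3.3}\eta]$, and by (R1) this set has diameter at most $C\sqrt n\la^{1.1}$.

The optimum $\sigma$ of the subfamily has excess at most $2\la^{3.06}\eta$ in $\cS'$. So it remains to check \eqref{eq:tame} for a member $M$ of excess $s\eta$ in $\cS'$ with $s>\la^{3.1}$. By the opening remark, (R1) and (R2),
\[
d(M,\sigma)\le d(M,M_0)+d(M_0,\sigma)\le C\sqrt n(\la^2+s^{1/3})\le C\sqrt n\,s\la^{-1.1}.
\]
Finally, $s\eta\le2(w(M)-w(\sigma))$.
\end{proof}

\subsection{Longer subtours}

We now remove terminals one at a time. When a removal invalidates the optimum, we replace it by a competitor from Lemma~\ref{lem:growth}. The next two lemmas show that a suitable competitor usually exists.

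Call two edges \emph{equivalent} in $\cA$ if they lie in the same members of $\cA[\la^{3.05}\eta]$.

\begin{lemma}\label{lem:classes}
For a fixed family $\cA$, the probability that it is tame and has more than $\la^8$ equivalence classes is at most $1/\la$.
\end{lemma}

\begin{proof}
Let $x=\la^{3.05}\eta$, and let $H$ be the union of the members of $\cA[x]$. Fix all weights outside a row $i$. For each column $j$, the least cost of a member through $(i,j)$ is $w_{ij}$ plus a constant. Given the smallest of these costs and its column, each of the others is within $x$ of it with probability at most $x$, independently. The same holds with rows and columns exchanged. So
\[
\E\sum_{z}\binom{\deg_H(z)-1}2\le n^3x^2=\la^{6.1},
\]
where $z$ runs over rows and columns. With probability at least $1-1/\la$, the vertices of degree at least three therefore have total degree at most $3\la^{7.1}$.

The edges common to all members are isolated in $H$. The other edges of $H$ form cycle components and at most $3\la^{7.1}$ paths whose inner vertices have degree two. Each such cycle or path meets at most two classes.

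Suppose $\cA$ is tame with restriction $F$, and that there are $j$ cycle components. On each of them some member $M$ differs from the optimum $\sigma$. Exchanging the component between $\sigma$ and $M$ gives two members of $\cM_F$ with the same total cost as $\sigma$ and $M$. So switching $\sigma$ on this component costs at most $2\la^{3.3}\eta$. Switching arbitrary sets of components gives $2^j$ members of $\cM_F[(2j+1)\la^{3.3}\eta]$. Now (R1) forces $j\le C\la^{6.6}$.
\end{proof}

For a terminal $i\in R_r$, follow the subtour of $M$ from $i$ until it next reaches a terminal. Let $\mathrm{end}_M(i)$ be the last column visited. It depends only on the links into rows outside $R_r$. A terminal is \emph{stuck} for a set of matchings if they all give it the same end.

\begin{lemma}\label{lem:stuck}
Fix $R_r$ and matchings $N_0,\dots,N_q$ with $q\le\la^8$. Let $U$ be the set of rows on which they do not all agree, and suppose that $r$ and $|U|$ lie in $[n^{0.49},n^{0.51}]$. With probability at least $1-\exp(-n^{0.01})$ over $\pi$, the fraction of stuck terminals is at most $6r/|U|$.
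\end{lemma}

\begin{proof}
Let $V=U\cup R_r$. From a column of $N_0(V)$, follow links and edges of $N_0$ until a row of $V$ is reached. This defines a uniformly random bijection $\psi:N_0(V)\to V$. Walks under any $N_a$ may use $\psi$ as a shortcut.

Sample $m=n^{0.01}$ terminals independently and treat them in turn, exposing values of $\psi$ as needed. If the terminal is not in $U$, take one step under $N_0$. This reaches a terminal with probability at most $(1+o(1))r/|U|$, in which case we give up. Otherwise we are at a row of $U$, where some $N_a$ differs from $N_0$. From that row follow $N_0$ to a terminal, and then follow $N_a$ from the same row to a terminal.

We also give up if a walk exceeds $n^{0.05}$ steps, or if a sampled or newly reached row shares a column in $\bigcup_aN_a$ with a row seen before. Each step ends the walk with probability at least $n^{-0.02}/3$, and at most $n^{0.07}$ rows are ever excluded. So these two events have conditional probability at most $n^{-0.3}$.

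If we do not give up, the two walks use disjoint sets of columns, and the terminal is not stuck. Hence the $m$th moment of the stuck fraction is at most $(2r/|U|)^m$. Apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Fix a sign $\epsilon$, and let $\sigma_r$ be the optimum of $\cF_r^\epsilon$. We let $r$ decrease from $r_0$ to $r_1$, as in the analysis of a randomized incremental algorithm~\cite{Seidel}. At time $r$ we know $W$, the sets $R_{r'}$ for $r'\ge r$, and the links into rows outside $R_r$.

The next terminal $i$ to be removed is uniform in $R_r$, and its link comes from a uniform one of the $r$ free columns. A member $M$ leaves the family exactly when this column is $\mathrm{end}_M(i)$. So $\sigma_{r-1}\ne\sigma_r$ with conditional probability $1/r$, and given this event $i$ is still uniform. Whp there are at most $\ln\la$ such changes in each dyadic range of $r$.

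Put $x_r=\la^{0.01}r/n^2+\la^{1.2}\eta$, and suppose $\cF_r^\epsilon$ is tame. Apply Lemma~\ref{lem:growth} with $\delta=\la^{0.05}/n$, where (ii) follows from \eqref{eq:tame}, and apply Lemma~\ref{lem:classes}. Outside an event of probability $2/\la$, the set $U(\cF_r^\epsilon,x_r)$ has at least $cn^2x_r$ rows and there are at most $\la^8$ classes.

For each class of $x_r$-variable edges of $\sigma_r$, choose a member of $\cF_r^\epsilon[x_r]$ that omits it. These members and $\sigma_r$ lie in $\cU$, and the rows on which they disagree are exactly $U(\cF_r^\epsilon,x_r)$. Lemma~\ref{lem:stuck} applies to them by a union bound over tuples from $\cU$. If the optimum changes and $i$ is not stuck, one of these members survives. Therefore
\[
\Pr\big(\cF_r^\epsilon\text{ is tame and }w(\sigma_{r-1})>w(\sigma_r)+x_r\big)\le\frac1r\Big(\frac3\la+\frac{Cr}{n^2x_r}\Big).
\]
The sum over $r_1<r\le r_0$ is $o(1)$.

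Whp $R_{r_0}$ misses every $P_a$ with $p_a\le h_1\la^{-0.02}$, so that $\cF_{r_0}\subseteq\cS'$. Lemma~\ref{lem:root}(d) and induction now give the following whp. If $r_1\le r\le r_0$ and $w(\sigma_r)\le g(h_1)+\la^{3.05}\eta$, then the family stays tame from time $r$ to time $r_1$, and
\begin{equation}\label{eq:descent}
w(\sigma_{r_1})\le w(\sigma_r)+\la^{0.02}r/n^2+\la^{1.41}\eta .
\end{equation}

For each $\ell=2^jh_1\le h_2$ with $j\ge0$, let $M$ be the cheapest matching of sign $\epsilon$ and girth at least $\ell$. Suppose $w(M)\le g(h_1)+\la^{3.05}\eta$. Then $M\in\cU$ by Lemma~\ref{lem:root}(d). Whp every member of $\cU$ has at most $\la^4$ subtours, since $\E\,2^{\#\text{cycles}}=n+1$. The terminals are independent of $M$. For $r=\la^{0.01}n/\ell$ they miss a given subtour with probability at most $e^{-\la^{0.01}}$. So whp $M\in\cF_r^\epsilon$ for all these $\ell$, and \eqref{eq:descent} gives
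\[
w(\sigma_{r_1})\le w(M)+2\la^{0.03}/(n\ell).
\]
Take $\ell=h_1$ and the sign of the optimum of $\cS(h_1)$. By Lemma~\ref{lem:root}(c), $g^*\le g(h_1)+2\la^{3.03}\eta$. The other values of $\ell$ then give (a) for $\ell\ge h_1$, and the largest gives (b). For $\ell<h_1$, a matching of girth at least $\ell$ lies in $\cS(\ell-1)$, and we use Lemma~\ref{lem:root}(a).
\end{proof}

\section{Branch-and-bound and short subtours}\label{sec:tree}

Put $T=g^*+\la^{0.005}\Delta$. Call a node \emph{upper} if its bound is at most $T$ and the solutions of all its proper ancestors have girth at most $h_2$. An upper node is a \emph{frontier} node if its own solution has girth above $h_2$.

\begin{thm}\label{thm:tree}
Whp the following hold.
\begin{enumerate}
\item[\rm(a)] There are at most $e^{\la^{0.17}}$ upper nodes. Every member of $\cF_{r_1}$ of cost at most $T$ lies in the cell of a frontier node.
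\item[\rm(b)] Each frontier node has a $C\la$-regular restriction $F$ such that $\cM_F$ and the node's cell have the same members of cost at most $T$. All but $\la^{0.5}$ constraints of $F$ hold throughout $\cF_{r_1}[\la^4\eta]$.
\item[\rm(c)] If $M$ is the solution of a frontier node, some matching of the opposite sign has girth above $h_2$ and cost at most $w(M)+C\Delta$.
\end{enumerate}
\end{thm}

By Theorem~\ref{thm:cost}(a) and Lemma~\ref{lem:root}(a), whp $g^*+\la^4\eta\le T_0$. Also, every $M\in\cS_k$ of girth $\ell\le h_2$ satisfies
\begin{equation}\label{eq:budget}
T-w(M)\le b(\ell).
\end{equation}

\subsection{The first levels}

The \emph{static tree} is obtained by branching on $P_{a+1}$ at every node of depth $a<k$, whether or not the node's solution contains it.

\begin{lemma}\label{lem:top}
Whp the true and static trees have the same nodes of depth at most $k$ and bound at most $T_0$. There are at most $e^{\la^{0.1}}$ of them. At most $\la^{0.1}$ edges of $P_1,\dots,P_k$ are $b(h_0)$-variable in $\cS_k$.
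\end{lemma}

\begin{proof}
The last claim follows from Lemma~\ref{lem:margin}(b) and Markov's inequality. For $0\le a\le k$ put $\bar p_a=\min\{p_{a+1},h_0\}$ and $x_a=\la^6/(n\bar p_a)$. Then $T_0\le g_a+x_a$ by Lemma~\ref{lem:root}(a). By Lemma~\ref{lem:margin}(b), whp for all $a'\le a\le k$ at most $\la^9p_{a'}/\bar p_a$ edges of $P_{a'}$ are $x_a$-variable in $\cS_a$. For each $a$, this number is less than one for all but $O(\ln^2\la)$ indices $a'$.

Consider a static node of depth $a$ and bound at most $g_a+x_a$. It is determined by the first edge its solution omits from each $P_{a'}$. That edge is either variable or the first edge omitted by all of $\cS_a[x_a]$. So there are at most $\exp(O(\ln^3\la))$ such nodes.

Dropping the forced edges that are not variable does not change the solution of such a node. The solution is therefore the optimum of a restriction with at most $\la^{10}$ constraints. By (R2) it is within distance $\sqrt n\la^C$ of $M_0$. Let $D_a$ be the set of rows on which one of these solutions differs from $M_0$. Then $\sum_a|D_a|h_0/n=o(1)$.

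The rows of $P_{a+1}$ are random given $D_a$, so whp they miss $D_a$ for every $a<k$. By Lemma~\ref{lem:links}, whp none of these solutions has a subtour of length at most $h_0$ that leaves the rows of $P_1,\dots,P_k$. Those of cost at most $T_0$ use only cheap edges. By Lemma~\ref{lem:root}(c), their subtours inside these rows are among $P_1,\dots,P_k$. So the algorithm chooses $P_{a+1}$ at depth $a$, and the lemma follows by induction.
\end{proof}

\subsection{The remaining upper nodes}

Below depth $k$, branching can create new short subtours. We show that it creates them too slowly to sustain the search. Let $\cI$ denote the information consisting of $W$, the numbering, and $P_1,\dots,P_k$ with their links. Let $t_0=C_0\la$, where $C_0$ is chosen in Lemma~\ref{lem:regular}.

A \emph{state} consists of a restriction $F$ and a list of subtours. Each static node of depth $k$ and bound at most $T_0$ gives an \emph{initial state}, whose list is $P_1,\dots,P_k$. To form its restriction, go through the node's $k$ forbidden edges in order, and then through its forced edges. Keep a constraint only if some matching of cost at most $T_0$ violates it while obeying those already kept.

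A matching of cost at most $T_0$ that obeys the kept constraints so far also obeys the discarded ones. So $\cM_F$ and the cell have the same members of cost at most $T_0$. A kept constraint forbidding an edge of $P_a$ has $|\xi|\le T_0-g_{a-1}$. A kept forcing constraint has $|\xi|\le b(h_0)$, and by Lemma~\ref{lem:top} there are at most $\la^{0.1}$ of these.

For an initial restriction $F$, let $H$ be the union of $M_0$ and the members of $\cM_F[2b(h_0)]$. Let $U_H$ be its set of rows of degree at least two. All edges of $H$ are cheap, and by (R2) and (R4) at most $n^{0.51}$ of them meet $U_H$. The set $U_H$ is determined by $W$ and $F$. A union bound over restrictions with at most $\la$ constraints shows that whp it always contains at most $n^{0.1}$ rows of $P_1,\dots,P_k$. We restrict attention to values of $\cI$ with these properties, and for which the conclusions about $W$, $P_1,\dots,P_k$ and the static tree in Corollary~\ref{cor:E} and Lemmas~\ref{lem:root} and~\ref{lem:top} hold.

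From a state whose restriction $F$ is $t_0$-regular we allow two kinds of move. Each adds a subtour $Z$ to the list. Let $M'_F$ be the cheapest member of $\cM_F$ whose sign differs from that of $M_F$.

A \emph{branching move} chooses an unlisted subtour $Z$ of $M_F$ of length $\ell\le h_2$, and an edge $e\in Z$. It goes through the constraints of the corresponding child, forced edges first, and appends those with $|\xi|\le b(\ell)$. We require that the constraint on $e$ is appended, that the new optimum costs at most $T_0$, and that one of the following holds:
\begin{enumerate}
\item[(B1)] $\ell>h_0$, and no earlier branching move used a longer subtour;
\item[(B2)] $\ell>h_0$, and $Z$ has a row where $M_F$ differs from the optimum of an earlier state;
\item[(B3)] $\ell\le h_0$, and $Z$ has a row where $M_F$ differs from $M_0$.
\end{enumerate}

A \emph{sign move} chooses an unlisted subtour $Z\not\subseteq M_F$ of $M'_F$ of length at most $h_2$. It forbids the first edge of $Z\setminus M_F$. By (R3) its margin is at most $C\Delta$.

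Both $M_F$ and $M'_F$ lie in the graph $H$ of the initial state. An unlisted subtour $Z$ of either matching, of length $\ell\le h_2$, is \emph{clean} if:
\begin{itemize}
\item it is disjoint from the listed subtours, and the only edges of $H$ with both ends on $Z$ or on listed subtours are the edges of these subtours;
\item it has at most $n^{0.1}$ rows in $U_H$ and at most $\la^{0.2}$ rows in $U(\cM_F,b(\ell))$.
\end{itemize}
A \emph{path} is a sequence of at most $\la^{0.2}$ moves on clean subtours, starting from an initial state. It appends at most $\la^{0.4}$ constraints, so every restriction on it has at most $\la$ constraints. Given $\cI$, a potential path occurs exactly when the links of its subtours are present. So Lemma~\ref{lem:links} applies conditionally on a path.

\begin{lemma}\label{lem:paths}
Given $\cI$, the expected number of paths with $j$ moves is at most $2^{-j}\exp(C\la^{0.16})$.
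\end{lemma}

\begin{proof}
We bound the expected number of ways to extend a path. In a branching move the row of $e$ lies in $U(\cM_F,b(\ell))$. Since $b(\ell)\ge\la^{1.51}\eta$, (R4) shows that this set has at most $C\la^{0.06}n/\ell$ rows. By Lemma~\ref{lem:links}, the expected number of branching moves of length $\ell$ is at most $C\la^{0.06}/\ell$. The expected number whose subtour also contains a prescribed row is at most $C\la^{0.06}/n$.

On $\cE$, each move changes the optimum on at most $C\sqrt n\la$ rows. So the expected number of moves of type (B2) is at most
\[
\la^{0.2}\cdot C\sqrt n\la\cdot h_2\cdot C\la^{0.06}/n=O(\la^{-0.19}).
\]
For type (B3) it is $O(\sqrt n\la^{2.06}h_0/n)$. For sign moves it is $O(\sqrt{n\la}\,h_2/n)$, by (R1) and (R3). Together these are less than $1/4$.

The lengths in moves of type (B1) are nondecreasing, and there are at most $2^j$ choices for the positions of these moves. So the expected number of paths from one initial state is at most
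\[
2^j4^{-j}\prod_{h_0<\ell\le h_2}\big(1-4C\la^{0.06}/\ell\big)^{-1}\le2^{-j}\exp(C\la^{0.16}).
\]
There are at most $e^{\la^{0.1}}$ initial states.
\end{proof}

\begin{lemma}\label{lem:clean}
Whp, at the end of every path whose last restriction $F$ is $t_0$-regular, all unlisted subtours of $M_F$ and $M'_F$ of length at most $h_2$ are clean.
\end{lemma}

\begin{proof}
Condition on the path. An unlisted subtour cannot lie inside the listed rows, because $H$ has no further edges there. At most $n^{0.11}$ edges of $H$ leave the listed subtours. So a subtour that meets them, or is joined to them by an edge of $H$, contains one of at most $n^{0.11}$ prescribed unlisted rows. A subtour with a chord in $H$ contains one of at most $n^{0.51}$ prescribed pairs of rows. By Lemma~\ref{lem:links}, these events have probability at most $n^{-0.3}$.

By the same lemma, a subtour disjoint from the list has $m=n^{0.1}$ rows in $U_H$ with probability at most $(2h_2|U_H|/n)^m/m!$. It has $m=\la^{0.2}$ rows in $U(\cM_F,b(\ell))$ with probability at most $\sum_{\ell\le h_2}\ell^{-1}(C\la^{0.06})^m/m!$. The total is at most $e^{-\la^{0.2}}$. Now use Lemma~\ref{lem:paths}.
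\end{proof}

A union bound over all restrictions gives regularity only for $t$ of order $\la^2$. We need $t$ of order $\la$, and we obtain it by weighting each restriction by its chance of occurring.

\begin{lemma}\label{lem:regular}
If $C_0$ is large enough, then whp the last restriction of every path is $t_0$-regular. This includes paths with no moves.
\end{lemma}

\begin{proof}
Condition on the row sets of $P_1,\dots,P_k$, but not on $W$. The restriction of a path begins by forbidding one edge in the rows of $P_a$ for each $a$ in some set $I\subseteq\{1,\dots,k\}$. Write $\xi_a$ for these margins. By Lemma~\ref{lem:root}(b), whp
\[
1\le n^C\prod_{a\in I}(1+np_a|\xi_a|)^{-2}
\]
for all paths. At most $\la^{0.5}$ further constraints follow, each with $|\xi|\le b(h_0)$. Label each of them to show whether it belongs to the initial state, whether it begins a move, and the kind of that move.

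Given $\cI$, a labelled restriction determines the matching used in each move. The constrained rows of a move must lie on one subtour of that matching, of length at most $h_2$ and disjoint from the earlier ones. By Lemma~\ref{lem:links}, this contributes a probability factor of at most $2h_2/n\le n^{-1/2}$ for each constraint of the move.

Now sum over all labelled restrictions and apply Lemma~\ref{lem:margin}(a), with $X$ the indicator that the restriction is not $t_0$-regular. An index $a\in I$ has $np_a$ choices of edge, and $\int(1+np_a|\xi|)^{-2}d\xi=2/(np_a)$. So the sum over $I$ and these edges contributes at most $3^k$.

A further constraint has at most $n^{3/2}$ choices of edge if it is initial. Otherwise it has $n^2$ choices and the factor $n^{-1/2}$. In both cases it contributes at most $Cn^{3/2}b(h_0)\le e^{2\la^{0.1}}$. By Theorem~\ref{thm:reg}, the probability of failure is at most
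\[
o(1)+n^C\cdot3^k\cdot e^{3\la^{0.6}}\cdot n^Ce^{-t_0},
\]
where $C$ does not depend on $C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
By Lemma~\ref{lem:paths}, whp there are at most $\frac12e^{\la^{0.17}}$ paths and none reaches the maximum number of moves. Assume also the conclusions of Lemmas~\ref{lem:top}, \ref{lem:clean} and~\ref{lem:regular}.

We claim that each upper node of depth at least $k$ corresponds to a path of branching moves, whose restriction agrees with the node's cell on matchings of cost at most $T$. This holds at depth $k$. Suppose it holds for a node that branches on a subtour $Z$ of length $\ell\le h_2$, and consider a child of bound at most $T$. The subtour $Z$ is unlisted, and hence clean. If an earlier move used a longer subtour, then $Z$ was absent from the solution at that time, because the algorithm takes a shortest subtour. If $\ell\le h_0$, then $Z$ is not a subtour of $M_0$. So one of (B1)--(B3) holds. By \eqref{eq:budget}, the constraint forbidding the child's edge is appended. Also by \eqref{eq:budget}, the forcing constraints not appended are redundant for matchings of cost at most $T$. This proves the claim, and with it the bound on the number of upper nodes.

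Paths do not depend on the terminals. Since $r_1h_2e^{\la^{0.17}}/n=o(1)$, whp $R_{r_1}$ misses $P_1,\dots,P_k$ and every subtour listed on a path. Then no member of $\cF_{r_1}$ contains one of these subtours. Following a member of cost at most $T$ down the tree leads to a frontier node. This proves (a).

We also have $\cF_{r_1}[\la^4\eta]\subseteq\cS_k[b(h_0)]$. So a member of this set can violate only constraints added by moves and initial constraints on variable edges. There are at most $\la^{0.4}+\la^{0.1}$ of these, which gives (b).

For (c), extend the path of the frontier node by sign moves for as long as $M'_F$ has a subtour of length at most $h_2$. These moves leave $M_F$ unchanged. The subtour is never contained in $M_F$, whose girth exceeds $h_2$. It is never listed, because $M'_F$ obeys $F$ and costs at most $T_0$. The process must stop before the maximum number of moves. At that point $M'_F$ is the required matching, by (R3).
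\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By Theorem~\ref{thm:cost}(a), every frontier node has bound at least $g^*-\Delta$. By Theorem~\ref{thm:tree} and (R1), whp for every constant $y\ge0$,
\begin{equation}\label{eq:count}
\text{the frontier cells contain at most $n^{C(1+y)}$ matchings of cost at most $g^*+y\Delta$.}
\end{equation}
It remains to show that $\OPT\le g^*+C\Delta$.

\begin{lemma}\label{lem:far}
Whp each of $\cF_{r_1}^+$ and $\cF_{r_1}^-$ contains $n$ members of $\cU$ that cost at most $g^*+C\Delta$ and have pairwise distances at least $\sqrt n$.
\end{lemma}

\begin{proof}
The optimum of $\cF_{r_1}$ lies in a frontier cell, so some frontier node has bound at most $g^*$. By Theorems~\ref{thm:tree}(c) and~\ref{thm:cost}(b), both sign classes are tame and have optima of cost at most $g^*+C\Delta$.

Let $\cA$ be one class and $\sigma$ its optimum. Take the restriction of the frontier node whose cell contains $\sigma$. By Lemma~\ref{lem:classes}, \eqref{eq:count} and Theorem~\ref{thm:tree}(b), whp the following hold for an absolute constant $C_1$.
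\begin{enumerate}
\item[(i)] $\cA$ is tame, it has at most $\la^8$ classes of edges, and $|\cA[\Delta]|\le n^{C_1}$.
\item[(ii)] $\sigma$ obeys a restriction $F$, all but $\la^{0.5}$ of whose constraints hold throughout $\cA[\la^3\eta]$. Every member of $\cA$ that obeys $F$ and has excess $y\Delta$ is within distance $C_1\sqrt{n\la}\,(1+y)^{1/3}$ of $\sigma$.
\end{enumerate}

Fix $\pi$ and the terminals, so that $\cA$ is a fixed family. Put $\delta=3(C_1+3)\la/n$. Let $B$ be the set of matrices that satisfy (i) and (ii) but for which $\cA[C_2\Delta]$ has no $n$ members at pairwise distances at least $\sqrt n$. We show that $\Pr(W\in B)\le1/n$ if $C_2$ is large. By Lemma~\ref{lem:scale}, it suffices to show that any collection $W_1,W_2,\dots\in B$ with distinct optima satisfying \eqref{eq:mutual} has at most $n^{C_1+2}$ members.

By \eqref{eq:mutual} and \eqref{eq:tame}, every $\sigma_t$ has excess at most $\la^3\eta$ in every $W_s$. Let $F_s$ be the restriction in (ii) for $W_s$, and put
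\[
G_s=\{\sigma_t:\sigma_t\text{ obeys }F_s\}.
\]
This set contains $\sigma_s$. It is determined by at most $\la^{0.5}$ constraints, and each matters only through its kind and the class of its edge in $W_1$. So there are at most $(2\la^8+1)^{\la^{0.5}}\le n$ different sets $G_s$.

Suppose $\sigma_t\in G_s$ has excess $y\Delta$ in $W_s$. Then \eqref{eq:mutual} and (ii) give $y\le C(1+y)^{1/3}$, so $y\le C_2$ for a suitable constant $C_2$. Since $W_s\in B$, the set $G_s$ is covered by fewer than $n$ balls of radius $\sqrt n$ centred at its members. By \eqref{eq:mutual}, the optima in the ball around $\sigma_t$ have excess at most $16\delta/\sqrt n\le\Delta$ in $W_t$. By (i) there are at most $n^{C_1}$ of them. The collection therefore has at most $n^{C_1+2}$ members.
\end{proof}

\begin{lemma}\label{lem:tour}
Whp $\OPT\le g^*+C\Delta$.
\end{lemma}

\begin{proof}
Write $r=r_1$. Condition on $W$, on $R_r$, and on the links into rows outside $R_r$. Choose the matchings of Lemma~\ref{lem:far}. By Lemma~\ref{lem:stuck} and a union bound over pairs from $\cU$, whp any two chosen from the same class have $o(r)$ stuck terminals.

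The remaining links form a uniform bijection $\psi$ from the free columns to $R_r$. A member $M$ of $\cF_r$ is a tour exactly when $\psi\circ\mathrm{end}_M$ is an $r$-cycle. Condition on the sign of $\psi$. One of the two classes then has the sign of a tour, and each of its members is a tour with probability $2/r$.

For two chosen members of this class, $\gamma=\mathrm{end}_M^{-1}\circ\mathrm{end}_{M'}$ is a permutation with $o(r)$ fixed points. Let $m_1,m_2,\dots$ be its cycle lengths. Boccara's formula~\cite{Boccara} (see~\cite[Section~2]{Stanley}) says that $\gamma$ is a product of two $r$-cycles in exactly $(r-1)!\,J$ ways, where
\[
J=\int_0^1\prod_i\big(z^{m_i}-(z-1)^{m_i}\big)\,dz .
\]
A fixed point contributes the factor $1$. A cycle of length $m\ge2$ contributes at most $(z^2+(1-z)^2)^{m/2}\le e^{-mz(1-z)}$ in absolute value. Hence $J\le(2+o(1))/r$. Both matchings are tours with conditional probability $2J/r\le(1+o(1))(2/r)^2$.

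The expected number of tours among the $n$ matchings is $2n/r\to\infty$. By Chebyshev's inequality, whp one of them is a tour.
\end{proof}

Now $\OPT\le T$. So a node of bound at most $\OPT$ is either upper or has its solution in a frontier cell. Distinct nodes have distinct solutions. By Theorem~\ref{thm:tree}(a) and \eqref{eq:count}, there are at most $n^C$ such nodes. This proves Theorem~\ref{thm:main} for exponential costs. It also shows that whp
\begin{equation}\label{eq:gap}
\OPT-w(M_0)\le C\la^3/n .
\end{equation}

For uniform costs, truncate all entries at $\tau=n^{-3/4}$. The squared Hellinger distance between the truncated uniform and exponential laws is $O(\tau^3)$. Since $n^2\tau^3\to0$, the two instances can be coupled so that their truncations agree whp. By (R5) and \eqref{eq:gap}, in both instances any assignment with an entry of at least $\tau$ costs more than the optimal tour of the exponential instance. So the two instances have the same optimum and the same nodes of bound at most $\OPT$. \qed

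\section{Proof of Theorem~\ref{thm:long}}\label{sec:long}

By the coupling just described, we may assume exponential costs. By \eqref{eq:gap} and (R1), whp all matchings of cost at most $\OPT$ lie in $\cM_\emptyset[C\la^3/n]$, which has at most $\exp(Cn^{1/3}\la^2)$ members. This gives the upper bound, for any choice of subtours.

This set does not depend on $\pi$. Since $\E\,2^{\#\text{cycles}}=n+1$, whp each of its members has at most $n^{1/3}\la^3$ subtours. So every subtour on which the algorithm branches has length at least $\ell=n^{2/3}\la^{-3}$.

Put $m=n^{1/3}\la^{-8}$, $\delta=m/n$ and $D=c\sqrt{nm}$ with $c$ small. We claim that whp $\cM_\emptyset[Cm^{3/2}\eta]$ contains $e^{m/10}$ matchings at pairwise distances at least $D$. Let $B$ be the set of matrices that satisfy $\cE$ but violate the claim, and consider a collection in $B$ with distinct optima satisfying \eqref{eq:mutual}. By \eqref{eq:mutual} and (R1), all its optima have excess at most $Cm^{3/2}\eta$ in $W_1$. They are therefore covered by fewer than $e^{m/10}$ balls of radius $D$ centred among them. The optima in the ball around $\sigma_t$ have excess at most $16cm^{3/2}\eta$ in $W_t$. By (R1) there are at most $e^{m/10}$ of them. Lemma~\ref{lem:scale} gives $\Pr(W\in B)\le e^{m/5-m/3}$, which proves the claim.

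Choose $e^{m/10}$ such matchings as a function of $W$. They have excess $O(\la^{-12}/n)$. Whp $p_1\le\la$, and by Lemma~\ref{lem:margin}(b) no edge of $P_1$ is $\la^{-2}/n$-variable in $\cS_0$. A tour omits an edge of $P_1$, so all the chosen matchings are cheaper than $\OPT$. Following each of them down the tree shows that it contains a subtour on which the algorithm branches.

A subtour common to two of them avoids the at least $D$ rows where they differ. The probability that they share a subtour of length at least $\ell$ is thus at most $ne^{-\ell D/n}=n\exp(-cn^{1/3}\la^{-7})$. By a union bound, whp no pair does. So the algorithm branches on at least $e^{m/10}=\exp(n^{1/3-o(1)})$ nodes. \qed

\section{Final remarks}\label{sec:final}

Theorems~\ref{thm:main} and~\ref{thm:long} use the same instances, the same relaxation and the same root gap, so the gap alone does not determine the size of the tree. What matters is the order in which it is closed. A subtour of length $\ell$ costs roughly $1/(n\ell)$ to remove. Branching on the shortest one addresses the largest remaining part of the gap, and few of its children survive for long.

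We have proved a polynomial bound with high probability. The statement about the expected size made by Bellmore and Malone remains open. We have also not determined the exponent in Theorem~\ref{thm:main}, and the value given by our proof is far from the tree sizes seen in practice.

\end{document}
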